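\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks[1]
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dd}{\,{\rm d}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assum}{Assumption}

\begin{document}

\title{On growth across a stable phase for non-selfadjoint evolutions and its application to the transition threshold of three-dimensional Kolmogorov flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\bf Abstract}
We prove the lower bound $\frac32$ for the transition threshold exponent of the three-dimensional Kolmogorov flow. For every small viscosity $\nu$ we construct a perturbation of size $O(\nu^{\frac32})$, in any given Sobolev space, whose streamwise dependent part is exponentially small initially and reaches a fixed power of $\nu$ at time $\frac{1}{2\nu}$. No forcing is added. Nonlinear enhanced dissipation, which is known for perturbations of size $c\nu^{\frac74}$, therefore fails at size $C\nu^{\frac32}$. The proof rests on a coercive estimate and a blow-up analysis at the degenerate critical point of the profile, carried out in complex time. An abstract theorem transports the unstable mode across the long initial period in which the flow is stable.

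\section{Introduction}

A laminar flow may be linearly stable at all Reynolds numbers and yet be sensitive to perturbations whose size vanishes with the viscosity. Finding the critical size is the transition threshold problem of Trefethen, Trefethen, Reddy, and Driscoll \cite{TTRD}. We study it for the Navier-Stokes equations
\begin{equation}\label{NS}
\partial_t \mathcal U+\mathcal U\cdot\nabla \mathcal U+\nabla \mathcal P=\nu\Delta \mathcal U+(\nu\sin y,0,0)\,,\qquad \nabla\cdot \mathcal U=0\,,
\end{equation}
on the torus $(x,y,z)\in\T_{L_1}\times\T_{2\pi}\times\T_{L_3}$. The Kolmogorov flow $\mathcal U^*=(\sin y,0,0)$ is a steady solution, and it is linearly stable when $L_1<2\pi$. We write $u=\mathcal U-\mathcal U^*$, and $u_{\ne}$ denotes $u$ minus its average in $x$.

For the two-dimensional linearized problem, $u_{\ne}$ decays on the time scale $\nu^{-\frac12}$. This was conjectured by Beck and Wayne \cite{BW}, and proved by Ibrahim, Maekawa, and Masmoudi \cite{IMM} and by Wei, Zhang, and Zhao \cite{WZZ}. In three dimensions, $x$-independent rolls of size $\varepsilon$ create a streak of size $\varepsilon/\nu$ in $u_1$, and this limits the admissible perturbations. The best known result is due to Li, Wei, and Zhang \cite{LWZ}. After a rescaling, it gives for $L_1=L_3<2\pi$
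\begin{equation}\label{LWZest}
\|u(0)\|_{H^2}\le c\nu^{\beta}\quad\Longrightarrow\quad \|u_{\ne}(t)\|_{L^2}\le Ce^{-c\sqrt\nu\, t}\|u(0)\|_{H^2}
\end{equation}
with $\beta=\frac74$. The threshold problem, as posed in \cite{LWZ}, has a second half: to show that stability is lost for larger perturbations.

The expected exponent comes from the plane Poiseuille flow, whose profile also has a nondegenerate maximum. For that flow, computations suggested $\frac74$ \cite{LHR}, and stability with this exponent was proved in \cite{CDLZ}. The formal asymptotics of Chapman \cite{Ch} predict instead $\frac32$, through a secondary instability of streaks that is concentrated near the maximum; see also \cite{RSBH}. On this basis Chen, Wei, and Zhang \cite{CWZ} asked whether $\frac74$ can be improved to $\frac32$ for the Kolmogorov flow. To our knowledge, no rigorous work shows that \eqref{LWZest} fails near this exponent. For the three-dimensional Couette flow, the solutions above the threshold in \cite{BGM} are not followed through the secondary instability. The optimality result \cite{LMZ} concerns the two-dimensional Couette flow and a different mechanism.

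Our main result establishes the instability half of the problem at Chapman's exponent.

\begin{thm}\label{thm.main}
Let $L_1,L_3>0$ and let $s\ge2$ be an integer. There exist $C,c,A,\nu_0>0$ such that the following holds for $0<\nu\le\nu_0$. There is a real divergence free $u_0\in H^s$ with
\begin{equation}
\|u_0\|_{H^s}\le C\nu^{\frac32}\,,\qquad \|u_{0,\ne}\|_{H^s}\le e^{-c\nu^{-1/2}}\,,
\end{equation}
for which the strong solution of \eqref{NS} with data $\mathcal U^*+u_0$ exists on $[0,\frac1{2\nu}]$ and satisfies
\begin{equation}
\big\|u_{\ne}\big(\tfrac{1}{2\nu}\big)\big\|_{L^2}\ge\nu^{A}\,.
\end{equation}
\end{thm}

\begin{cor}
The implication \eqref{LWZest} is false for every $\beta<\frac32$. It remains false if $H^2$ is replaced by any $H^s$ and the decay factor by $\nu^{-N}e^{-\nu^{\theta}t}$, with any $N$ and any $\theta<1$.
\end{cor}

\begin{rem}{\rm
The optimal exponent in \eqref{LWZest} thus lies in $[\frac32,\frac74]$, and the value proposed in \cite{CWZ} cannot be lowered. We do not treat stability between these exponents. The number $A$ given by our proof is large. Hence the theorem shows growth by an exponentially large factor and the loss of enhanced dissipation. It does not show a departure of order one or a transition to turbulence; cf.\ \cite{Wa} for this distinction.}
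\end{rem}

We now describe the proof. Rolls of size $\nu\sigma$ produce a streak of size $\sigma$. The natural growth rate of its instability is $\sigma$, which beats the dissipation rate $\nu^{\frac12}$ when $\sigma=M\nu^{\frac12}$ with $M$ large.

To find this instability we follow the method of \cite[Section 3.2]{IMM}, which has two ingredients. First, the Hamiltonian structure turns the pairing with $(I+\Delta^{-1})w$ into a coercive estimate for the inviscid operator at the edge of its spectrum. Second, a contradiction argument and a rescaling around the degenerate critical point reduce the resolvent problem to an ordinary differential equation. In \cite{IMM} the limit equation has only the trivial solution, and this yields stability. In the presence of a streak we obtain
\begin{equation}\label{limit}
q\,(p''-k^2p)=\tfrac32\,q'p'\,,\qquad q(z)=\zeta-a\cos mz\,,
\end{equation}
which has nontrivial periodic solutions with $\Im\zeta>0$. The scaling behind this reduction is that of \cite{Ch}.

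An unstable eigenvalue of the developed streak is not enough for Theorem \ref{thm.main}. The streak starts from zero, so there is a stable phase whose length is a small multiple of $\nu^{-1}$. Without noise, the unstable mode must be supplied by the initial data and survive this phase, in which we cannot follow any eigenvalue. Moreover, errors of polynomial size are amplified exponentially afterwards.

We resolve both difficulties in complex time. The coercive estimate makes the linearized operator sectorial, and the growth exponent becomes a subharmonic function of the starting time. Harmonic measure then shows that the stable phase costs only a small fraction of the later growth. Complex time paths are classical for delayed bifurcations of ordinary differential equations \cite{Ne}. The nonlinear solution is obtained by a high order expansion as in Grenier \cite{Gr}, except that we use about $\nu^{-1}$ terms and solve for each of them in the complex domain.

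Section \ref{sec.abs} contains the abstract theorem. Section \ref{sec.Kol} verifies its assumptions for the Kolmogorov flow with a streak. Section \ref{sec.NL} treats the nonlinear problem and proves Theorem \ref{thm.main}.

\section{Abstract result}\label{sec.abs}

We consider an evolution $h\,\partial_\tau u=A(\tau)u$, $0<h\ll1$, in a Hilbert space $X$. Its instability is under control only away from $\tau=0$.

Fix $T=\frac12$, $K\ge1$, $b\ge0$, and a Lipschitz function $a$ on $[-1,1]$ such that
\begin{equation}\label{a}
0\le a(r)\le Kr^2\ \text{ on }[-1,1]\,,\qquad a(r)\ge r^2/K\ \text{ on }[0,T]\,.
\end{equation}
For small $\eta>0$ we put
\begin{equation}\label{lines}
\vartheta=\eta^3\,,\qquad \tau_j(r)=r-i(T-r)\tan j\vartheta\,,\qquad -5\eta\le r\le T\,,\quad j=1,2\,.
\end{equation}
The constants $K$ and $C$ are independent of $\eta$ and $h$. Constants with subscripts may depend on those subscripts, but not on $h$. We take $K_\eta\ge1$.

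\begin{assum}\label{as1}
The bounded operators $S(\tau,\tau')$ are holomorphic in $\{|\tau|,|\tau'|<1,\ \Re\tau'<\Re\tau\}$ and satisfy $S(\tau,\tau')S(\tau',\tau'')=S(\tau,\tau'')$. Moreover, $\|S(\tau,\tau')\|\le K/h$ if $\arg(\tau-\tau')=\frac\pi4$.
\end{assum}

We write $S_j(r,r')=S(\tau_j(r),\tau_j(r'))$ and $S_j(r,r)=I$.

\begin{assum}\label{as2}
There are semigroups $e^{\xi A_j(r)}$ with $\|e^{\xi A_j(r)}\|\le K_\eta e^{\xi(ba(r)+K\vartheta)}$ such that, for every $\ell>0$,
\begin{equation*}
\|S_j(r+h\xi,r)-e^{\xi A_j(r)}\|\le K_{\eta,\ell}\,h^{\frac12}\,,\qquad 0\le\xi\le2\ell\,,\quad r+h\xi\le T\,.
\end{equation*}
\end{assum}

\begin{assum}\label{as3}
There is $b'\in(0,b)$, independent of $\eta$ and $h$, with the following property. For $r\in[\eta,T]$ there are projections $\Pi_j(r)\ne0$ commuting with $e^{\xi A_j(r)}$, whose norms and Lipschitz constants in $r$ are at most $K_\eta$, and
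\begin{equation*}
\|e^{\xi A_j(r)}\Pi_j u\|\ge K_\eta^{-1}e^{\xi(ba(r)-K\vartheta)}\|\Pi_j u\|\,,\qquad
\|e^{\xi A_j(r)}(I-\Pi_j)\|\le K_\eta e^{\xi(b'a(r)+K\vartheta)}\,.
\end{equation*}
\end{assum}

\begin{lem}\label{lem.upper}
Under Assumption \ref{as2}, if $h$ is small in terms of the constants appearing there, then
\begin{equation}\label{upper}
\|S_j(r,r')\|\le C_\eta\exp\Big(\frac1h\int_{r'}^r\big(ba+(K+1)\vartheta\big)\Big)\,.
\end{equation}
\end{lem}

\noindent{\it Proof.} Fix $\ell$ so that $6K_\eta^2\le e^{\vartheta\ell}$. For $\xi\in[\ell,2\ell]$ and small $h$ we have $\|S_j(r+h\xi,r)\|\le e^{\xi(ba(r)+(K+1)\vartheta)}$. Shorter steps are bounded by $C_\eta$. We multiply these bounds. The Riemann sum in the exponent differs from the integral in \eqref{upper} by $O(\ell)$. \hfill$\Box$

\begin{thm}\label{thm.abs}
Suppose that Assumptions \ref{as1}, \ref{as2}, and \ref{as3} hold, and let $0<b_0<b$. If $\eta$ is small in terms of $K,a,b,b',b_0$, and $h$ is then small enough, there exist $r_-\in[-2\eta,-\eta]$ and $u_-\in X$ such that $u(r)=S_1(r,r_-)u_-$ satisfies $\|u(T)\|=1$ and
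\begin{equation}\label{back}
\|u(r)\|\le C_\eta\exp\Big(-\frac1h\int_r^T\big(b_0a+(K+1)\vartheta\big)\Big)\,,\qquad r_-\le r\le T\,.
\end{equation}
\end{thm}

\noindent{\it Proof.} {\bf Step 1: Invariant cones.} Let $\ell$ be as in the previous proof. For $r\ge\eta$ set $\mathcal C(r)=\{u:\|(I-\Pi_j(r))u\|\le\|\Pi_j(r)u\|\}$. Since $a(r)\ge\eta^2/K$ and $\vartheta=\eta^3$, we have $(b-b')a(r)\ge(2K+1)\vartheta$ for small $\eta$.

Let $\xi\in[\ell,2\ell]$, $r'=r+h\xi$, and $u'=S_j(r',r)u$. For small $h$ the assumptions give
\begin{align*}
\|(I-\Pi_j(r'))u'\|&\le2K_\eta e^{\xi(b'a(r)+K\vartheta)}\|u\|\,,\\
\|\Pi_j(r')u'\|&\ge(3K_\eta)^{-1}e^{\xi(ba(r)-K\vartheta)}\|u\|\qquad\text{if }u\in\mathcal C(r)\,.
\end{align*}
By the choice of $\ell$ it follows that
\begin{align}
u\in\mathcal C(r)\quad&\Longrightarrow\quad u'\in\mathcal C(r')\ \text{ and }\ \|u'\|\ge e^{\xi(ba(r)-(K+1)\vartheta)}\|u\|\,,\label{cone1}\\
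u'\notin\mathcal C(r')\quad&\Longrightarrow\quad\|u'\|\le e^{\xi(b'a(r)+(K+1)\vartheta)}\|u\|\,.\label{cone2}
\end{align}

\noindent{\bf Step 2: Crossing the stable phase.} Set
\begin{equation*}
\Gamma=b\int_0^Ta\,,\qquad \Phi(\tau')=h\log\|S(T,\tau')\|\,.
\end{equation*}
The function $\Phi$ is subharmonic. Let $\mathcal H$ be the half of the disc $|\tau'-\tau_1(0)|\le4\eta$ that lies below the line $\tau_1$. From $\tau'\in\mathcal H$ we move in the direction $\frac\pi4$ until we meet this line, and then follow it to $T$. Assumption \ref{as1}, \eqref{upper}, and $\int_{-4\eta}^0a\le C\vartheta$ give
\begin{equation*}
\Phi\le\Gamma+C\vartheta\qquad\text{on }\mathcal H
\end{equation*}
for small $h$. On the other hand, we can apply \eqref{cone1} along the line $\tau_2$ to a nonzero vector in the range of $\Pi_2(\eta)$. Since $\int_0^\eta a\le C\vartheta$, this gives
\begin{equation*}
\Phi(\tau_2(\eta))\ge\Gamma-C\vartheta\,.
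\end{equation*}

The point $\tau_2(\eta)$ lies in $\mathcal H$. Its distance from the center is about $\eta$, and its distance from the diameter is comparable to $\vartheta$. By scaling and the Hopf lemma, the harmonic measure $\omega$ of the segment $\tau_1([-2\eta,-\eta])$ seen from this point is at least $\vartheta/(C\eta)$. Let $\Phi_*$ be the maximum of $\Phi$ on that segment, attained at $\tau_1(r_-)$. The two-constants theorem \cite[Section 4.3]{Ra} yields
\begin{equation*}
\Gamma-C\vartheta\le\omega\,\Phi_*+(1-\omega)(\Gamma+C\vartheta)\,,\qquad\text{and hence}\qquad\Phi_*\ge\Gamma-C\eta\,.
\end{equation*}

\noindent{\bf Step 3: Conclusion.} Choose $u_-$ with $\|u(T)\|=1$ and $\|u_-\|\le2e^{-\Phi_*/h}$. Then \eqref{upper} gives
\begin{equation}\label{rough}
\|u(r)\|\le C_\eta\exp\Big(\frac1h\Big(C\eta-b\int_r^Ta\Big)\Big)\,.
\end{equation}
Since $(b-b_0)\int_{T/2}^Ta$ is a fixed positive number, this proves \eqref{back} for $r\le\frac T2$.

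Next we divide $[\frac T4,\frac T2]$ and $[\frac T2,T]$ into steps as in Step 1. Suppose that $u(\frac T2)\notin\mathcal C(\frac T2)$. By \eqref{cone1}, $u$ is then outside the cone at all earlier nodes. Combining \eqref{rough} at $\frac T4$, \eqref{cone2} on $[\frac T4,\frac T2]$, and \eqref{upper} on $[\frac T2,T]$, we obtain
\begin{equation*}
1=\|u(T)\|\le C_\eta\exp\Big(\frac1h\Big(C\eta-(b-b')\int_{T/4}^{T/2}a\Big)\Big)\,.
\end{equation*}
This is false for small $\eta$ and $h$. So $u(\frac T2)\in\mathcal C(\frac T2)$, and \eqref{cone1} gives \eqref{back} on $[\frac T2,T]$. \hfill$\Box$

\section{Application to Kolmogorov flow}\label{sec.Kol}

We fix a multiple $k_0\ge2$ of $2\pi/L_1$ and consider streamwise frequencies $k\in k_0\N$. A large multiple $m$ of $2\pi/L_3$ will be fixed in Lemma \ref{lem.ode}. The slow time is $\tau=\nu t$, and the amplitude of the streak is $\sigma$, where $\nu^{\frac12}\le\sigma\ll1$.

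\subsection{Construction of the streak}

Consider the rolls
\begin{equation*}
\mathcal R(\tau)=-e^{-(1+m^2)\tau}\big(0,\ \cos y\cos mz,\ m^{-1}\sin y\sin mz\big)\,.
\end{equation*}
Their stream function is an eigenfunction of the Laplacian. Hence
\begin{equation}\label{streak}
\mathcal U^\sigma=\big(\sin y+\sigma v(\tau,y,z),0,0\big)+\nu\sigma\mathcal R(\tau)
\end{equation}
solves \eqref{NS} whenever
\begin{equation}\label{eq.v}
\partial_\tau v-\Delta v=-\mathcal R_2\cos y-\sigma\mathcal R\cdot\nabla v\,.
\end{equation}
For $\sigma=0$ the solution vanishing at $\tau=0$ is
\begin{equation*}
v_1=e^{-m^2\tau}\Big(\frac{1-e^{-\tau}}2+\frac{e^{-\tau}-e^{-4\tau}}6\cos2y\Big)\cos mz\,.
\end{equation*}
At the maximum of the profile it equals
\begin{equation*}
v_1(\tau,\tfrac\pi2,z)=a(\tau)\cos mz\,,\qquad a(\tau)=\tfrac16e^{-m^2\tau}\big(3-4e^{-\tau}+e^{-4\tau}\big)\,.
\end{equation*}
We have $a(\tau)=\tau^2+O(\tau^3)$ and $a>0$ on $\R\setminus\{0\}$, so \eqref{a} holds.

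\begin{lem}\label{lem.streak}
Equation \eqref{eq.v} has a solution $v$ that is holomorphic near $\{|\tau|\le1\}$, is real for real $\tau$, and satisfies for every $s$
\begin{equation*}
\sup_{|\tau|\le1}\big(\|v-v_1\|_{H^s}+\|\partial_\tau(v-v_1)\|_{H^s}\big)\le C_s\sigma\,,\qquad\|v(0)\|_{H^s}\le C_s\sigma^2\,.
\end{equation*}
\end{lem}

\noindent{\it Proof.} Let $v_2$ solve $\partial_\tau v_2-\Delta v_2=-\mathcal R\cdot\nabla v_1$ with $v_2(0)=0$. It is a trigonometric polynomial with entire coefficients, and $v_1+\sigma v_2$ solves \eqref{eq.v} up to $O(\sigma^2)$. We solve \eqref{eq.v} with the data $v_1+\sigma v_2$ at $\tau=-2$. The solution is holomorphic for $\Re\tau>-2$. Energy estimates along the rays $|\arg(\tau+2)|\le\frac\pi4$ give $v-v_1-\sigma v_2=O(\sigma^2)$ in every $H^s$ near the unit disc. \hfill$\Box$

\subsection{Coercive estimate}

Until the end of this section, functions depend on $(y,z)$ and carry the factor $e^{ikx}$. Thus $\nabla=(ik,\partial_y,\partial_z)$, except that $\partial_x$ annihilates the coefficients. We write $\|\cdot\|$ for the $L^2$ norm and set
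\begin{equation*}
\epsilon=\frac\nu k\,,\qquad\Lambda=(k^2-\partial_z^2)^{\frac12}\,,\qquad\G f=(kf_1,kf_2,kf_3,\partial_zf_2,\partial_zf_3)\,.
\end{equation*}
Let $X=X_k$ be the space of divergence free fields with the norm $\|u\|_X=\|\G u\|$. The Leray projection satisfies $\|\G\PP f\|\le C\|\G f\|$, as one sees from its symbol.

For a complex valued function $V(y,z)$ and $U=\sin y+V$ we define
\begin{equation*}
H_Vu=\PP\Big(Uu+\frac1{ik}(u\cdot\nabla U)e_1\Big)+i\epsilon\Delta u\,.
\end{equation*}
The linearization at $(U,0,0)$ is $\partial_tu=-ikH_Vu$. Uniformly in $k$, the operator $H_0-i\epsilon\Delta$ is bounded on $X$, and $\|H_V-H_0\|_{X\to X}\le C\|V\|_{C^1}$. The resolvent of $H_V$ is compact, so an a priori bound implies invertibility. The equation $(c-H_V)u=\PP f$ reads
\begin{equation}\label{res}
Du+\frac ik(u\cdot\nabla U)e_1+\nabla P=f\,,\qquad\nabla\cdot u=0\,,\qquad D=c-U-i\epsilon\Delta\,.
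\end{equation}

We use three Hardy inequalities. For $0<d\le1$ let $\varrho_d^2=1-\sin y+d^2$. Let $\beta_d(y)=d^{-1}\beta((y-\frac\pi2)/d)$, where $\beta\ge0$ is smooth, is supported in $[-1,1]$, and has integral one. Then
\begin{gather}
\|\psi\|\le C\|(1-\sin y)^{\frac12}\nabla\psi\|\,,\label{H1}\\
\Big\|\frac\psi{\varrho_d}\Big\|_{L^2_y}\le C\|\psi'\|_{L^2_y}+Cd^{-\frac12}|\psi(\tfrac\pi2)|\,,\qquad
\Big\|\frac{\psi-\int\psi\beta_d}{\varrho_d^2}\Big\|_{L^2_y}\le C\Big\|\frac{\psi'}{\varrho_d}\Big\|_{L^2_y}\,.\label{H2}
\end{gather}
For \eqref{H1}, write $1=(1-\sin y)-(\cos y)'$ and integrate by parts. The inequalities \eqref{H2} are the usual ones on a half line, since $\varrho_d\approx|y-\frac\pi2|+d$ for $|y-\frac\pi2|\le\pi$.

\begin{prop}\label{prop.coer}
Let $\kappa\in(0,1)$, $\varphi\in[0,\frac\pi2)$, $\nu^{\frac12}\le\gamma\le1$, and $\rho^2=1-\sin y+\gamma$. Suppose that
\begin{equation}\label{adm}
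\|V\|_{C^4}\le\gamma/\kappa\,,\qquad\Re(e^{-i\varphi}c)\ge\kappa\,,\qquad\Re\big(e^{-i\varphi}(c-U)\big)\ge\kappa\rho^2\,.
\end{equation}
For a solution of \eqref{res} set
\begin{equation*}
E=\|\G f/\rho\|+\gamma^{-\frac12}\|V\|_{C^4}\big(\|u_2\|+\|u_3\|\big)\,,\qquad\rho_c^2=\rho^2+|c-1|\,.
\end{equation*}
Then, with $C$ depending only on $\kappa$ and $L_3$,
\begin{equation}\label{coer}
\|u\|_X+\|\nabla u_2\|+\|u_2/\rho_c\|\le C\gamma^{-\frac12}E\,,\qquad(\epsilon\sin\varphi)^{\frac12}\|\Delta u_2\|\le CE\,.
\end{equation}
\end{prop}

\noindent{\it Proof.} We have $|\nabla U|\le C\rho$ and $\epsilon\le\gamma^2$. The bounds $|c-U|\ge\kappa\rho^2$ and $|c-1|\le|c-U|+C\rho^2$ give $|c-U|\ge\rho_c^2/C$.

\noindent{\bf Step 1: The equation for $\phi=u_2$.} The divergence of \eqref{res} is $\Delta P=2u\cdot\nabla U+\nabla\cdot f$. Applying $\Delta$ to the second component of \eqref{res}, we obtain
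\begin{equation}\label{OS}
\begin{split}
D\Delta\phi-U\phi&=-\Lambda^2f_2-\partial_y(ikf_1+\partial_zf_3)-2\partial_y(V_zu_3)\\
&\qquad+2\partial_z(V_z\phi)-(V+V_{yy}+V_{zz})\phi\ =:\ \nabla\cdot F\,,
\end{split}
\end{equation}
where $\|F/\rho\|\le CE$. Let $\phi_0$ solve $\nabla\cdot(D\nabla\phi_0)=\nabla\cdot F$. This is an elliptic problem of index zero. Testing it with $e^{i\varphi}\phi_0$ and using \eqref{adm} and \eqref{H1}, we get uniqueness, hence existence, and
\begin{equation}\label{phi0}
\|\rho\nabla\phi_0\|+\|\phi_0\|+(\epsilon\sin\varphi)^{\frac12}\|\Delta\phi_0\|\le CE\,.
\end{equation}
The remainder $\phi_1=\phi-\phi_0$ and $w=\Delta\phi_1$ satisfy
\begin{equation}\label{eq.w}
Dw-U\phi_1=F_1:=U\phi_0-\nabla U\cdot\nabla\phi_0\,,\qquad\|F_1\|\le CE\,.
\end{equation}

\noindent{\bf Step 2: The Hamiltonian identity.} As in \cite{IMM}, we pair \eqref{eq.w} with $g=(I+\Delta^{-1})w=w+\phi_1$. The left-hand side of \eqref{eq.w} equals $(c-U)g-c\phi_1-i\epsilon\Delta w$, so
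\begin{equation*}
\int(c-U)|g|^2+c\big(\|\nabla\phi_1\|^2-\|\phi_1\|^2\big)+i\epsilon\big(\|\nabla w\|^2-\|w\|^2\big)=\langle F_1,g\rangle\,.
\end{equation*}
We multiply by $e^{-i\varphi}$ and take the real part. Since $k\ge2$, this gives $\|\rho g\|^2+\|\nabla\phi_1\|^2\le CE\|g\|$ and $\|w\|\le2\|g\|$. Therefore
\begin{equation}\label{phi1}
\|\nabla\phi_1\|\le C\gamma^{-\frac12}E\,,\qquad\|w\|+\|g\|\le C\gamma^{-1}E\,.
\end{equation}

\noindent{\bf Step 3: The value at the critical point.} We claim that
\begin{equation}\label{trace}
\|\phi_1/\rho_c\|\le C\gamma^{-\frac12}E\,.
\end{equation}
Put $d^2=\gamma+|c-1|$, and rewrite \eqref{eq.w} as
\begin{equation*}
\phi_1\sin y=(c-\sin y-i\epsilon\Delta)w-F_2\,,\qquad F_2=F_1+Vg\,,\qquad\|F_2\|\le CE\,.
\end{equation*}
We treat each Fourier mode in $z$ separately; on it $\Lambda$ is a number $\alpha\ge2$. If $\alpha d\ge1$, then $\|\phi_1/\rho_c\|\le\alpha\|\phi_1\|\le\|\nabla\phi_1\|$. If $\alpha d<1$, we integrate against $\beta_d$. We use $w=\Delta\phi_1$, move all derivatives but one onto $\beta_d$, and recall that $\epsilon\le d^4$. This gives
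\begin{equation*}
\Big|\int\phi_1\beta_d\sin y\dd y\Big|\le Cd^{\frac12}\|\nabla\phi_1\|+Cd^{-\frac12}\|F_2\|\,.
\end{equation*}
The same bound follows for $|\phi_1(\frac\pi2)|$. Now \eqref{H2}, \eqref{phi1}, and summation over the modes prove \eqref{trace}. Together with \eqref{phi0} and \eqref{phi1}, this yields all the bounds on $u_2$ in \eqref{coer}.

\noindent{\bf Step 4: The other components.} Set $\chi=k\Lambda^{-1}(\partial_zu_1-iku_3)$ and $\Theta=\Lambda^{-1}\partial_z$. Incompressibility gives $ku_1=i(\phi_y+\partial_zu_3)$, so that $\chi=i(\Theta\phi_y-\Lambda u_3)$. Hence
\begin{equation}\label{chi}
\|u\|_X\le C\big(\|\chi\|+\|\nabla\phi\|\big)\,,\qquad\|\Lambda^{-1}\chi\|\le\|\nabla\phi\|+\|u_3\|\,.
\end{equation}
Eliminating $P$ from the first and third components of \eqref{res}, we find $D\chi=-i\cos y\,\Theta\phi+G$, where
\begin{equation*}
G=\Lambda^{-1}\big(k\partial_zf_1-ik^2f_3-i\partial_z(V_y\phi)-iV_{zz}u_3+iV_z\phi_y\big)+(\Lambda^{-1}V\Lambda-V)\chi\,.
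\end{equation*}
The symbol of $\Lambda$ is $1$-Lipschitz. Expanding $V$ in a Fourier series in $z$, we see that the last term has norm at most $C\|V\|_{C^4}\|\Lambda^{-1}\chi\|$. Thus $\|G/\rho\|\le CE$.

Let $\mathfrak m=\cos y/(c-U)$. Its derivatives of order $j\le2$ are bounded by $C\gamma^{-j/2}\rho_c^{-1}$. So $\psi=\mathfrak m\Theta\phi_1$ satisfies $\|\psi\|\le C\gamma^{-\frac12}E$ and $\|\Delta\psi\|\le C\gamma^{-\frac32}E$, by \eqref{phi1} and \eqref{trace}. Moreover,
\begin{equation*}
D(\chi+i\psi)=-i\cos y\,\Theta\phi_0+G+\epsilon\Delta\psi\,.
\end{equation*}
The right-hand side divided by $\rho$ has norm at most $CE$. Testing with $e^{i\varphi}(\chi+i\psi)$ gives $\|\rho(\chi+i\psi)\|\le CE$. Hence $\|\chi\|\le C\gamma^{-\frac12}E$, and \eqref{chi} concludes the proof. \hfill$\Box$

\begin{cor}\label{cor.sector}
Let $\varphi\in[0,\frac\pi2)$ with $\cos\varphi\ge\kappa$, and let $\gamma'=\Re(e^{-i\varphi}(c-1))\ge\nu^{\frac12}$. Then $\|(c-H_0)^{-1}\|_{X\to X}\le C_\kappa/\gamma'$.
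\end{cor}

\noindent{\it Proof.} For bounded $\gamma'$ we apply Proposition \ref{prop.coer} with $V=0$ and $\gamma=\min(\gamma',1)$. For large $\gamma'$ we use $\|(c-1-i\epsilon\Delta)^{-1}\|\le1/\gamma'$ and a Neumann series. \hfill$\Box$

\subsection{The limit problem}

Let $\Sigma_k$ be the set of $\zeta$ with $\Im\zeta>0$ for which \eqref{limit} with $a=1$ has a nontrivial $L_3$-periodic solution.

\begin{lem}\label{lem.ode}
{\rm (i)} If $\zeta\notin[-1,1]$ and \eqref{limit} with $a=1$ has a nontrivial periodic solution, then ${\rm dist}(\zeta,[-1,1])\le\frac{3m}{4k}$.

\noindent{\rm (ii)} For each $\delta>0$ the set $\Sigma_k\cap\{\Im\zeta\ge\delta\}$ is finite.

\noindent{\rm (iii)} If $m$ is large, then $\Sigma_{k_0}\ne\emptyset$.
\end{lem}

\noindent{\it Proof.} (i) We have $p'\not\equiv0$, and $2k\|p'\|\le\|p''-k^2p\|\le\frac32m\|1/q\|_{L^\infty}\|p'\|$.

(ii) Write the equation as $(q^{-\frac32}p')'=k^2q^{-\frac32}p$. Its monodromy matrix has determinant one. Thus $\Sigma_k$ is the set where the trace, a holomorphic function of $\zeta$, equals $2$. By (i) this set is bounded, and therefore it is discrete.

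(iii) In the variable $\theta=mz$ the equation becomes the system $p_\theta=q^{\frac32}\Psi$, $\Psi_\theta=\delta q^{-\frac32}p$, with $\delta=k_0^2/m^2$. The trace of its monodromy over $[0,2\pi]$ is
\begin{equation*}
2+\delta\,I_+(\zeta)I_-(\zeta)+O(\delta^2)\,,\qquad I_\pm(\zeta)=\int_0^{2\pi}(\zeta-\cos\theta)^{\pm\frac32}\dd\theta\,,
\end{equation*}
locally uniformly in $\Im\zeta>0$. For $\zeta=it$ with $t>0$, the number
\begin{equation*}
e^{-\frac{3\pi i}4}I_+(it)=\int_0^{2\pi}(t+i\cos\theta)^{\frac32}\dd\theta
\end{equation*}
is real. It is positive for large $t$, and it tends to $\cos\frac{3\pi}4\int|\cos\theta|^{\frac32}<0$ as $t\to0$. So $I_+$ has a zero in the upper half plane. Since $I_+I_-\not\equiv0$, the Hurwitz theorem gives a point of $\Sigma_{k_0}$ for small $\delta$. \hfill$\Box$

\medskip

We fix such an $m$ from now on. Let $b_k=\max\Im\Sigma_k$, with $b_k=0$ if $\Sigma_k$ is empty. By Lemma \ref{lem.ode}, $\mu_*=\sup_kkb_k$ belongs to $(0,\frac34m]$. We fix $k_*$ such that
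\begin{equation}\label{kstar}
k_*b_{k_*}>\mu_*/2\,.
\end{equation}
We also fix $b'\in(0,b_{k_*})$ such that $\Im\Sigma_{k_*}$ does not meet $(b',b_{k_*})$.

\subsection{Estimate for resolvent}

In this subsection
\begin{equation*}
V=\sigma v(\tau)\,,\quad c=1+\sigma\zeta\,,\quad\rho^2=1-\sin y+\sigma\,,\quad\|f\|_*=\sigma^{-\frac12}\|\G f/\rho\|\,.
\end{equation*}
Let $\vartheta'\in(0,\frac\pi4)$. Suppose that $(\tau,\zeta)$ ranges over a compact set on which $|\tau|\le1$ and
\begin{equation}\label{admq}
\min_z\Im\big(e^{i\vartheta'}q(z)\big)>0\,,\qquad q(z)=\zeta-a(\tau)\cos mz\,.
\end{equation}
We have $\sigma|v-a\cos mz|\le C\sigma(|y-\frac\pi2|+\sigma)\le C\sigma^{\frac12}\rho^2$. Hence, for small $\sigma$, \eqref{adm} holds with $\gamma=\sigma$, $\varphi=\frac\pi2-\vartheta'$, and $\kappa$ depending only on $\vartheta'$ and the compact set. Proposition \ref{prop.coer} gives
\begin{equation}\label{apriori}
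\|u\|_X\le C\|f\|_*+C\big(\|u_2\|+\|u_3\|\big)\le C\|f\|_*+\frac Ck\|u\|_X\,,
\end{equation}
with $C$ independent of $k$. This settles large $k$. For fixed $k$ we use a contradiction argument.

\begin{prop}\label{prop.blow}
Fix $k$. Let $\sigma_n\to0$, $\nu_n/\sigma_n^2\to0$, $\tau_n\to\tau$, and $\zeta_n\to\zeta$, where $|\tau_n|\le1$ and $(\tau,\zeta)$ satisfies \eqref{admq}. Consider \eqref{limit} with $a=a(\tau)$.

\noindent{\rm (i)} If \eqref{limit} has no nontrivial periodic solution, then the solutions of \eqref{res} satisfy $\|u\|_X\le C\|f\|_*$ for all large $n$.

\noindent{\rm (ii)} Otherwise, there are solutions of \eqref{res} with $\liminf\|u_n\|_X>0$ and $\|f_n\|_*\to0$.
\end{prop}

\noindent{\it Proof of {\rm (i)}.} Suppose that $\|u\|_X=1$ and $\|f\|_*\to0$ along a subsequence. We omit the index $n$, and write $d=\sigma^{\frac12}$ and $\phi=u_2$. In Proposition \ref{prop.coer} we have $E\le Cd$ and $\rho_c\approx\rho$. Thus
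\begin{equation}\label{bounds}
\|\nabla\phi\|+\|\phi/\rho\|\le C\,,\qquad\epsilon^{\frac12}\|\Delta\phi\|\le Cd\,.
\end{equation}

\noindent{\bf Step 1: $\|\phi\|\to0$.} Any weak limit $\phi_\infty\in H^1$ satisfies $(1-\sin y)^{-\frac12}\phi_\infty\in L^2$. By \eqref{OS} it solves $(1-\sin y)\Delta\phi_\infty=\sin y\,\phi_\infty$. We test with $\phi_\infty/(1-\sin y)$, cut off near $y=\frac\pi2$, and remove the cutoff. This gives
\begin{equation*}
\|\nabla\phi_\infty\|^2+\int\frac{\sin y}{1-\sin y}|\phi_\infty|^2=0\,.
\end{equation*}
The potential is at least $-\frac12$ and $k\ge2$, so $\phi_\infty=0$. The Rellich theorem proves the claim.

\noindent{\bf Step 2: The pressure.} From $\partial_yP=f_2-D\phi$, Step 1, and \eqref{bounds}, we get $\|\partial_yP/\rho\|\to0$. Set $p_n(z)=d^{-\frac32}\int P\beta_d\dd y$. Then \eqref{H2} gives
\begin{equation}\label{Pp}
\|(P-d^{\frac32}p_n)/\rho^2\|\to0\,.
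\end{equation}
The first and third components of \eqref{res} imply
\begin{equation}\label{hor}
(\partial_z^2-k^2)P=D\phi_y+U_y\phi+2V_zu_3+ikf_1+\partial_zf_3\,.
\end{equation}
We integrate this against $\beta_d$. On the support of $\beta_d$ we have $|c-U|+|V_z|\le Cd^2$ and $|U_y|+\rho\le Cd$. The viscous term contributes at most $C\epsilon d^{-\frac32}\|\Delta\phi\|$. By \eqref{bounds}, every term on the right contributes $O(d^{\frac32})$ in $L^2_z$. So $p_n$ is bounded in $H^2$, and we may assume that $p_n\to p$ in $H^1$.

\noindent{\bf Step 3: Rescaling.} Put $y=\frac\pi2+dY$. The functions $d^{\frac12}u_3$ are bounded in $L^2(\!\dd Y\!\dd z)$. The functions $d^{-\frac12}\phi$ are bounded in the norm $\|\partial_Y\cdot\|+\|\cdot/\langle Y\rangle\|$. Let $\tilde u_3$ and $\tilde\phi$ be their weak limits on $\R\times\T_{L_3}$. Locally uniformly,
\begin{equation*}
\sigma^{-1}(c-U)\to Q:=q(z)+\tfrac12Y^2\,,\qquad d^{-1}U_y\to-Y\,,\qquad\sigma^{-1}V_z\to-q'\,.
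\end{equation*}
Also $d^{-\frac32}P\to p$ in $L^2_{loc}$ by \eqref{Pp}. The viscous terms disappear in the sense of distributions, because $\epsilon/\sigma^2\to0$. The third component of \eqref{res} and \eqref{hor} become
\begin{equation}\label{hydro}
Q\tilde u_3=-p'\,,\qquad p''-k^2p=Q\tilde\phi_Y-Y\tilde\phi-2q'\tilde u_3\,.
\end{equation}
By \eqref{admq}, $q$ avoids $(-\infty,0]$, so $Q\ne0$. We can thus rewrite \eqref{hydro} as
\begin{equation}\label{hydro2}
\partial_Y(\tilde\phi/Q)=\partial_z(Q^{-2}p')-k^2Q^{-2}p\,.
\end{equation}
Since $\tilde\phi/Q\in L^2$ and $\int_\R Q^{-2}\dd Y=\frac\pi{\sqrt2}q^{-\frac32}$, integration in $Y$ gives \eqref{limit}. Hence $p=0$, and \eqref{Pp} shows that $\|P/\rho^2\|\to0$.

\noindent{\bf Step 4: Contradiction.} We test $Du_3=f_3-\partial_zP$ with $e^{i\varphi}u_3/\rho^2$. Using \eqref{adm} and $|\rho'|\le1$, we obtain
\begin{equation*}
\kappa\|u_3\|^2\le C\epsilon\sigma^{-2}\|u_3\|^2+\|f_3/\rho^2\|\,\|u_3\|+\|P/\rho^2\|\,\|\partial_zu_3\|\to0\,.
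\end{equation*}
Now Step 1 and the first inequality in \eqref{apriori} give $\|u\|_X\to0$, which is a contradiction.

\medskip
\noindent{\it Proof of {\rm (ii)}.} Let $p$ be a nontrivial solution and $\tilde u_3=-p'/Q$. Define $\tilde\phi$ by integrating \eqref{hydro2} from $Y=-\infty$. By \eqref{limit}, the integral of the right-hand side over $\R$ vanishes. So $\tilde\phi=O(\langle Y\rangle^{-1})$ and $\tilde u_3=O(\langle Y\rangle^{-2})$, and each derivative in $Y$ gains a factor $\langle Y\rangle^{-1}$. Take a fixed cutoff $\chi_0(y)$ equal to one near $\frac\pi2$, and set
\begin{equation*}
u_2=\chi_0d^{\frac12}\tilde\phi\,,\quad u_3=\chi_0d^{-\frac12}\tilde u_3\,,\quad u_1=\frac ik(\partial_yu_2+\partial_zu_3)\,,\quad P=\chi_0d^{\frac32}p\,.
\end{equation*}
Then $\liminf\|u\|_X>0$. Moreover, $|u_1|+|u_3|\le Cd^{\frac32}\rho^{-2}$ and $|u_2|\le Cd^{\frac32}\rho^{-1}$, with the corresponding bounds for derivatives.

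Define $f$ by \eqref{res}. The leading terms of $f_1$ and $f_3$ cancel by \eqref{hydro}. The errors in the coefficients, and their $z$ derivatives, are
\begin{equation*}
c-U-\sigma Q=O(\rho^4+\sigma\rho)+o(\sigma)\,,\qquad U_y+dY=O(\rho^3+\sigma)\,.
\end{equation*}
The component $f_2$ and the cutoff errors are $O(d^{\frac32}\rho)$, apart from viscous terms. Therefore
\begin{equation*}
|\G f|\le Cd^{\frac32}\big(\rho+o(\sigma)\rho^{-2}+\epsilon\rho^{-4}\big)\,,
\end{equation*}
and $\|f\|_*\le C(d^{\frac12}+o(1)+\epsilon\sigma^{-2})\to0$. \hfill$\Box$

\subsection{Estimate for evolution operator}

We linearize \eqref{NS} at \eqref{streak} in the frame moving in $x$ with speed $1+K_0\sigma$, where $K_0$ is fixed in the next lemma. On the mode $k$ the equation is
\begin{equation}\label{evol}
h_k\,\partial_\tau u=-i\big(B_k(\tau)-K_0\big)u-\epsilon\,\PP(\mathcal R\cdot\nabla u+u\cdot\nabla\mathcal R)\,,
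\end{equation}
where
\begin{equation*}
h_k=\frac\nu{k\sigma}\,,\qquad B_k(\tau)=\frac{H_{\sigma v(\tau)}-1}\sigma\,.
\end{equation*}
This is a holomorphic first order perturbation of the Stokes equation. Its Duhamel series defines a holomorphic evolution operator $S^{(k)}(\tau,\tau')$ on $X_k$ for $\Re\tau'<\Re\tau$.

Put $B^0=(H_0-1)/\sigma$. The operator $B_k(\tau)-B^0$ is bounded and Lipschitz in $\tau$, uniformly in $k$, $\sigma$, and $\nu$. The last term of \eqref{evol} is bounded in $X$ by $C\epsilon\|\nabla u\|_X$. Along a segment $\tau=\tau'+h_k\xi e^{i\vartheta'}$ with $0<\vartheta'\le\frac\pi2-\nu$, we have $\epsilon\le\nu\le2\cos\vartheta'$, and so
\begin{equation}\label{energy}
\frac{{\rm d}}{{\rm d}\xi}\|u\|_X^2+\frac{\epsilon\cos\vartheta'}\sigma\|\nabla u\|_X^2\le\frac C\sigma\|u\|_X^2\,.
\end{equation}
Here $C$ does not depend on $K_0\ge0$, because the term with $K_0$ is dissipative. In particular,
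\begin{equation}\label{energy2}
\epsilon\cos\vartheta'\int\|\nabla u\|_X^2\dd\xi\le\sigma\|u(0)\|_X^2+C\int\|u\|_X^2\dd\xi\,.
\end{equation}

\begin{lem}\label{lem.steep}
There is $K_0\ge2$ such that $\|S^{(k)}(\tau,\tau')\|\le C/\sigma$ for all $k$, whenever $\frac\pi4\le\arg(\tau-\tau')\le\frac\pi2-\nu$.
\end{lem}

\noindent{\it Proof.} Let $\vartheta'=\arg(\tau-\tau')$, $\varphi=\frac\pi2-\vartheta'\le\frac\pi4$, and $A^0=-ie^{i\vartheta'}(B^0-K_0)$. We have
\begin{equation*}
\lambda-A^0=-ie^{i\vartheta'}(K_0+e^{i\varphi}\lambda-B^0)\,.
\end{equation*}
By Corollary \ref{cor.sector}, $\|(\lambda-A^0)^{-1}\|\le C/K_0$ for $\Re\lambda\ge0$. By the Plancherel theorem, convolution with $e^{\xi A^0}$ has norm at most $C/K_0$ on $L^2_\xi X$.

For a suitable $C_1$, the function $u^0=e^{\xi(A^0-C_1/\sigma)}u(0)$ is bounded in $X$ by $e^{-\xi/\sigma}\|u(0)\|_X$. The difference $u-u^0$ vanishes at $\xi=0$. It solves the equation generated by $A^0$, with a source made of $C_1\sigma^{-1}u^0$, the bounded operator $B_k-B^0$ applied to $u$, and the last term of \eqref{evol}. By \eqref{energy2} and $\epsilon\le2\cos\vartheta'$, this source has $L^2_\xi X$ norm at most
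\begin{equation*}
C\sigma^{-\frac12}\|u(0)\|_X+C\|u\|_{L^2_\xi X}\,.
\end{equation*}
For large $K_0$ we conclude that $\|u\|_{L^2_\xi X}\le C\sigma^{-\frac12}\|u(0)\|_X$. Integrating \eqref{energy} finishes the proof. \hfill$\Box$

\begin{prop}\label{prop.verify}
There is $K$ such that the following holds for every small $\eta$. There exists $M\ge1$ such that, if $\sigma=M\nu^{\frac12}$ and $\nu$ is small, then $S^{(k)}$ satisfies Assumptions \ref{as1} and \ref{as2} with $h=h_k$ and $b=b_k$. The constants are independent of $k$. For $k=k_*$, Assumption \ref{as3} holds as well.
\end{prop}

\noindent{\it Proof.} Assumption \ref{as1} follows from Lemma \ref{lem.steep}, since $h_k\le\sigma$. Let $\vartheta'=j\vartheta$ and $\tau=\tau_j(r)$, and define
\begin{equation*}
A_j(r)=-i(1+i\tan\vartheta')\big(B_k(\tau)-K_0\big)\,,\qquad\lambda=-i(1+i\tan\vartheta')(\zeta-K_0)\,.
\end{equation*}

\noindent{\bf Step 1: Large $\lambda$.} Suppose that $|\arg\lambda|\le\frac\pi2+\frac\vartheta2$. Then $\arg(\zeta-K_0)\in[-3\vartheta,\pi-\frac\vartheta2]$. So there is $\varphi\in[0,\frac\pi2-\frac\vartheta4]$ with $\Re(e^{-i\varphi}\zeta)\ge\vartheta|\lambda|/C$. Corollary \ref{cor.sector} and a Neumann series give a radius $R_\eta$ such that
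\begin{equation}\label{far}
\|(\lambda-A_j(r))^{-1}\|\le C_\eta/|\lambda|\,,\qquad|\lambda|\ge R_\eta\,,\quad|\arg\lambda|\le\tfrac\pi2+\tfrac\vartheta2\,.
\end{equation}

\noindent{\bf Step 2: Bounded $\lambda$.} We have $\Re\lambda=\Im\zeta+(\Re\zeta-K_0)\tan\vartheta'$ and $|a(\tau)-a(r)|\le C\vartheta$. By Lemma \ref{lem.ode} (i) there is $K$, independent of $k$ and $\eta$, with the following properties.
\begin{itemize}
\item[(a)] If $\Re\lambda\ge K\vartheta$, then $\Im(e^{i\vartheta'}q)\ge\vartheta$. If moreover \eqref{limit} with $a=a(\tau)$ has a nontrivial periodic solution, then $\zeta=a(\tau)\zeta'$ with $\zeta'\in\Sigma_k$.
\item[(b)] If $\zeta=a(\tau)\zeta'$ with $\zeta'\in\Sigma_k$, then $|\Re\lambda-a(r)\Im\zeta'|\le(K-1)\vartheta$ and $|\lambda|\le K$.
\end{itemize}
We may assume that $R_\eta>K$. Consider the compact set of pairs $(r,\lambda)$ with $|\lambda|\le R_\eta$ and $\Re\lambda\ge K\vartheta$ for which either $|\lambda|=R_\eta$, or
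\begin{equation*}
|\Re\lambda-a(r)\Im\zeta'|\ge K\vartheta\qquad\text{for all }\zeta'\in\Sigma_k\,.
\end{equation*}
On this set the solutions of \eqref{res} satisfy
\begin{equation}\label{near}
\|u\|_X\le C_\eta\|f\|_*\,,\qquad\text{and hence}\qquad\|(\lambda-A_j(r))^{-1}\|\le C_\eta\,,
\end{equation}
provided that $\sigma$ and $\nu/\sigma^2$ are small in terms of $\eta$. For large $k$ this is \eqref{apriori}. For each of the finitely many remaining $k$, a sequence of counterexamples would contradict Proposition \ref{prop.blow} (i).

\noindent{\bf Step 3: The frozen semigroup.} The Dunford integral, \eqref{far}, and \eqref{near} give the bound on $e^{\xi A_j(r)}$ in Assumption \ref{as2}.

Let $k=k_*$, $b=b_{k_*}$, and $r\ge\eta$. For small $\eta$ the strip
\begin{equation*}
b'a(r)+K\vartheta\le\Re\lambda\le ba(r)-K\vartheta
\end{equation*}
has nonempty interior, and it is covered by \eqref{far} and \eqref{near}. Let $\Pi_j(r)$ be the Riesz projection for the region
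\begin{equation*}
\mathcal O=\{\Re\lambda\ge ba(r)-K\vartheta,\ |\lambda|\le R_\eta\}\,.
\end{equation*}
Contour integrals along the two edges of the strip give the two inequalities of Assumption \ref{as3}. The resolvent identity gives the Lipschitz bound.

Suppose that $\Pi_j(r_n)=0$ along a sequence with $r_n\to r$, $\sigma_n\to0$, and $\nu_n/\sigma_n^2\to0$. Then the resolvent is holomorphic in $\mathcal O$. By the maximum principle, the bound $\|u\|_X\le C_\eta\|f\|_*$ extends from $\partial\mathcal O$ to $\mathcal O$. Choose $\zeta'\in\Sigma_{k_*}$ with $\Im\zeta'=b$. By (b), the value of $\lambda$ corresponding to $\zeta=a(\tau_j(r))\zeta'$ lies in $\mathcal O$ for large $n$. This contradicts Proposition \ref{prop.blow} (ii). So $\Pi_j(r)\ne0$ if $\sigma$ and $\nu/\sigma^2$ are small. We now fix $M$ so that $\nu/\sigma^2=M^{-2}$ is small enough for this step and for Step 2.

\noindent{\bf Step 4: Slow variation.} For $0\le\xi\le2\ell$ we compare \eqref{evol} on the line $\tau_j$ with the frozen semigroup by the Duhamel formula. The variation of $B_k$ is $O(\ell h_k)$. By \eqref{energy2}, the last term of \eqref{evol} contributes at most $C_{\eta,\ell}\,\epsilon^{\frac12}\sup\|u\|_X$. Since $\epsilon=\sigma h_k\le h_k$, the difference is at most $K_{\eta,\ell}\,h_k^{\frac12}\|u(0)\|_X$. \hfill$\Box$

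\section{Application to the nonlinear problem}\label{sec.NL}

We may assume that $s\ge4$. Let $b_0=\mu_*/(2k_*)$; by \eqref{kstar} we have $b_0<b_{k_*}$. We fix $\eta$ as required by Theorem \ref{thm.abs} and Proposition \ref{prop.verify}, and then fix $M$. From now on $\sigma=M\nu^{\frac12}$, $h=\nu/\sigma$, and constants may depend on $\eta$, $M$, and $s$. Set
\begin{equation*}
W(r)=-\int_r^T\Big(\frac{\mu_*}2a+k_*(K+1)\vartheta\Big)\,,
\end{equation*}
which is increasing with $W(T)=0$.

Theorem \ref{thm.abs} with $k=k_*$ provides $r_-\in[-2\eta,-\eta]$ and a solution $u_+$ of \eqref{evol}, starting at $\tau_1(r_-)$, such that
\begin{equation}\label{uplus}
\|u_+(T)\|_X=1\,,\qquad\|u_+(\tau_1(r))\|_X\le Ce^{W(r)/h}\,.
\end{equation}
If $n\ge2$ and $1\le j\le n$, then $jk_*b_{jk_*}\le\mu_*\le n\mu_*/2$. So Lemma \ref{lem.upper} gives
\begin{equation}\label{harm}
\|S^{(jk_*)}(\tau_1(r),\tau_1(r'))\|\le Ce^{n(W(r)-W(r'))/h}\,.
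\end{equation}

In the moving frame, the perturbation $\tilde u=\mathcal U-\mathcal U^\sigma$ satisfies
\begin{equation}\label{NL}
\nu\partial_\tau\tilde u+\mathcal L(\tau)\tilde u=-\PP(\tilde u\cdot\nabla\tilde u)\,.
\end{equation}
Here $\mathcal L(\tau)$ is $-\nu\Delta$ plus a first order operator with uniformly smooth coefficients, and it preserves each harmonic $e^{ijk_*x}$. We expand $\tilde u$ on the shrinking triangles
\begin{equation*}
\mathcal D_n=\{\Re\tau\ge r_n,\ |\Im\tau|\le(T-\Re\tau)\tan\vartheta\}\,,\qquad r_n=r_-+n\nu\,,
\end{equation*}
for $0\le n\le N=\lfloor\eta/(2\nu)\rfloor$. They all contain $[0,T]$, and their lower edge lies on the line $\tau_1$.

Let $Z_n^s$ be the space of divergence free fields $u=\sum_{|j|\le n}u_j(\tau,y,z)e^{ijk_*x}$ that are continuous on $\mathcal D_n$, holomorphic inside, and real for real $\tau$. Its norm is
\begin{equation*}
\|u\|_{n,s}=\sum_{|j|\le n}\ \sup_{\tau\in\mathcal D_n}e^{-nW(\Re\tau)/h}\|u_j(\tau)e^{ijk_*x}\|_{H^s}\,.
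\end{equation*}
We write $\|\cdot\|'_{n,s}$ for the same norm with the supremum taken over $\mathcal D_{n-1}$.

\begin{lem}\label{lem.solve}
There is $B\ge1$ such that the following statements hold for small $\nu$.

\noindent{\rm (i)} The field $u^{(1)}(\tau)=u_+(\tau)e^{ik_*x}+\overline{u_+(\bar\tau)}e^{-ik_*x}$ satisfies $\|u^{(1)}\|_{1,s}\le\nu^{-B}$.

\noindent{\rm (ii)} Let $2\le n\le N$, and let $f$ be a field as above, defined on $\mathcal D_{n-1}$, with harmonics $|j|\le n$. Then $\nu\partial_\tau u+\mathcal Lu=f$ has a solution $u\in Z_n^s$ with $\|u\|_{n,s}\le\nu^{1-B}\|f\|'_{n,s-1}$.
\end{lem}

\noindent{\it Proof.} Consider a path whose direction has cosine at least $\nu/2$, and let $t$ be its arclength divided by $\nu$. Along it, a solution of $\nu\partial_\tau u+\mathcal Lu=f$ satisfies
\begin{equation*}
\frac{{\rm d}}{{\rm d}t}\|u\|_{H^s}^2+\nu^2\|u\|_{H^{s+1}}^2\le C\|u\|_{H^{s+1}}\big(\|u\|_{H^s}+\|f\|_{H^{s-1}}\big)\,.
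\end{equation*}
By interpolation, there is $B_0=B_0(s)$ such that
\begin{equation}\label{Hs}
\frac{{\rm d}}{{\rm d}t}\|u\|_{H^s}^2+\frac{\nu^2}2\|u\|_{H^{s+1}}^2\le\nu^{-B_0}\big(\|u\|_{L^2}^2+\|f\|_{H^{s-1}}^2\big)\,.
\end{equation}
On all paths below, $t\le C/\nu$ and $W(\Re\tau)$ increases. So it suffices to prove weighted $L^2$ bounds along them, with the loss of a fixed power of $\nu$. We treat each harmonic of $f$ separately, normalized so that $\|f\|_{H^{s-1}}\le e^{nW(\Re\tau)/h}$.

\noindent{\bf Case 1: $j>0$.} We solve with zero data at $\tau_1(r_{n-1})$. The Duhamel integral does not depend on the path, and it defines a holomorphic function. To reach $\tau\in\mathcal D_n$ we first follow the lower edge, and then a segment in the direction $\frac\pi2-\nu$. This segment has horizontal extent at most $\nu/2$, so the path exists and stays in $\mathcal D_{n-1}$. By \eqref{harm} and Lemma \ref{lem.steep}, any two ordered points $\tau',\tau''$ of the path satisfy
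\begin{equation*}
\|S^{(jk_*)}(\tau'',\tau')\|\le C\sigma^{-1}e^{n(W(\Re\tau'')-W(\Re\tau'))/h}\,.
\end{equation*}
Hence $\|u\|_{L^2}\le C\nu^{-\frac32}e^{nW/h}$ along the path.

\noindent{\bf Case 2: $j<0$.} We set $u_j(\tau)=\overline{u_{-j}(\bar\tau)}$.

\noindent{\bf Case 3: $j=0$.} We solve with zero data at the real point $r_{n-1}$, so that the solution is real for real $\tau$. We use straight segments to the points of $\mathcal D_n$; their directions have cosine at least $\nu/2$. The components $u_\perp=(u_2,u_3)$ solve the two-dimensional equations linearized at the rolls $\nu\sigma\mathcal R$. Absorbing the transport term into the dissipation, we get
\begin{equation*}
\frac{{\rm d}}{{\rm d}t}\|u_\perp\|\le C\sigma^2\|u_\perp\|+\|f\|\,,\qquad
\frac{{\rm d}}{{\rm d}t}\|u_1\|\le C\sigma^2\|u_1\|+C\|u_\perp\|+\|f\|\,.
\end{equation*}
Since $\sigma^2t\le CM^2$, we obtain $\|u\|_{L^2}\le C\nu^{-2}e^{nW/h}$. This proves (ii).

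For (i) we use the paths of Case 1 with $n=1$. The $L^2$ bound follows from \eqref{uplus} and Lemma \ref{lem.steep}. Each path begins with a piece of the lower edge of $t$-length at least $\frac12$. On this piece, parabolic smoothing raises $L^2$ to $H^s$ at the cost of a fixed power of $\nu$. After that we apply \eqref{Hs}. \hfill$\Box$

\medskip
\noindent{\it Proof of Theorem \ref{thm.main}.} For $2\le n\le N$ we define $u^{(n)}$ by Lemma \ref{lem.solve} (ii) with
\begin{equation*}
f=-\sum_{i=1}^{n-1}\PP\big(u^{(i)}\cdot\nabla u^{(n-i)}\big)\,.
\end{equation*}
The weights are multiplicative and $H^{s-1}$ is an algebra. So for small $\nu$,
\begin{equation*}
\|u^{(n)}\|_{n,s}\le\nu^{-B}\sum_{i=1}^{n-1}\|u^{(i)}\|_{i,s}\|u^{(n-i)}\|_{n-i,s}\,.
\end{equation*}
Comparison with the Catalan numbers gives
\begin{equation}\label{catalan}
\|u^{(n)}\|_{n,s}\le\nu^{-B}(4\nu^{-2B})^{n-1}\,.
\end{equation}
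Let $\delta=\nu^{5B}$ and $u^{\rm app}=\sum_{n=1}^N\delta^nu^{(n)}$. On $[0,T]$ this field is real and satisfies $\|u^{\rm app}(\tau)\|_{H^s}\le e^{W(\tau)/h}\le1$. It solves \eqref{NL} up to a residual whose $H^{s-1}$ norm is at most $CN^2(4\nu^{3B})^N\le\nu^N$.

Let $\tilde u$ be the solution of \eqref{NL} with $\tilde u(0)=u^{\rm app}(0)$. In the real time $t=\tau/\nu$, the difference $e=\tilde u-u^{\rm app}$ obeys the standard energy inequality
\begin{equation*}
\frac{{\rm d}}{{\rm d}t}\|e\|_{H^{s-1}}\le C\big(1+\|e\|_{H^{s-1}}\big)\|e\|_{H^{s-1}}+\nu^N\,,\qquad e(0)=0\,.
\end{equation*}
Since $N\ge\eta/(4\nu)$, we have $\nu^Ne^{C/\nu}\le e^{-1/\nu}$ for small $\nu$. So the solution exists on $0\le t\le\frac1{2\nu}$, and there $\|e\|_{H^{s-1}}\le e^{-1/\nu}$.

The initial perturbation of the Kolmogorov flow is
\begin{equation*}
u_0=\sigma v(0)e_1+\nu\sigma\mathcal R(0)+u^{\rm app}(0)\,.
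\end{equation*}
By Lemma \ref{lem.streak}, the first two terms have $H^s$ norm at most $C(\sigma^3+\nu\sigma)\le C\nu^{\frac32}$, and they do not depend on $x$. The last term is bounded by $e^{W(0)/h}$, where $W(0)<0$ is fixed and $1/h=M\nu^{-\frac12}$. This proves both bounds on $u_0$.

Finally, \eqref{uplus} gives $\|u^{(1)}(T)\|_{H^1}\ge1/C$, while $\|u^{(1)}(T)\|_{H^2}\le\nu^{-B}$. By interpolation, $\|u^{(1)}(T)\|_{L^2}\ge\nu^B/C$. The field $u^{(1)}$ has zero average in $x$, and the change of frame preserves all norms. Therefore \eqref{catalan} yields
\begin{equation*}
\big\|u_{\ne}\big(\tfrac1{2\nu}\big)\big\|_{L^2}\ge\frac{\delta\nu^B}C-8\delta^2\nu^{-3B}-e^{-1/\nu}\ge\nu^{6B+1}
\end{equation*}
for small $\nu$. This is the assertion with $A=6B+1$. \hfill$\Box$

\end{document}
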